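\documentclass[10pt]{article}
\usepackage[top=0.8in,bottom=1.1in,left=0.9in,right=0.9in]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{remark}[thm]{Remark}
\setlist[enumerate]{nolistsep,label=(\roman*)}
\newcommand{\C}{\mathbb C}
\newcommand{\R}{\mathbb R}
\newcommand{\Nc}{\mathcal N}
\newcommand{\Mc}{\mathcal M}
\newcommand{\Lc}{\mathcal L}
\newcommand{\Ec}{\mathcal E}
\newcommand{\Hp}{\mathbf H}
\newcommand{\Js}{J_{\mathrm{st}}}
\newcommand{\db}{\bar\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\newcommand{\tn}[1]{|\!|\!|#1|\!|\!|}

\begin{document}
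\title{The Newlander--Nirenberg Theorem for Measurable Structures\\ of Large Dilatation}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The measurable Riemann mapping theorem solves the Beltrami equation in one complex variable whenever the coefficient has $L^\infty$ norm less than $1$. We prove an almost everywhere version in every dimension and in the same range. Namely, an almost everywhere limit of smooth integrable Beltrami matrices of operator norm at most $\kappa<1$ has bi-H\"older holomorphic charts outside a closed null set. More generally this holds for limits of complex structures that are uniformly tamed by closed $2$-forms, such as the complex structures of uniformly equivalent K\"ahler metrics. The main estimate gives a chart of definite size for every tame complex structure that is close to the standard one in $L^1$. It assumes no modulus of continuity and no smallness in $L^\infty$. We give an example to show that taming cannot be dropped in complex dimension at least three.
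\end{abstract}
{\small\tableofcontents}

\section{Introduction}

Identify $\R^{2n}$ with $\C^n$ and denote the standard complex structure by $\Js$. A \textbf{measurable almost complex structure} on an open set $U\subseteq\C^n$ is a locally bounded measurable matrix field $J$ with $J^2=-I$. A function $f\in H^1_\loc$ is \textbf{$J$-holomorphic} if $df\circ J=i\,df$ almost everywhere. The basic example is the Beltrami system
\begin{equation}\label{Eq:Beltrami}
\frac{\partial f}{\partial\bar z^j}=\sum_{k=1}^nA_j^k\frac{\partial f}{\partial z^k},\quad 1\le j\le n,\qquad\text{where }\|A(z)\|\le\kappa<1\text{ in operator norm}.
\end{equation}
There are two classical existence theorems.

\setcounter{thm}{-1}
\begin{prop}\label{Prop:Classical}\
\begin{enumerate}
\item (Newlander--Nirenberg \cite{NN}) If $J$ is smooth and integrable, that is, its bundle of $(0,1)$-vectors is involutive, then there are smooth $J$-holomorphic coordinates near every point.
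\item (Morrey \cite{Morrey}, see also \cite{AB}) If $n=1$ and $A$ is measurable, then \eqref{Eq:Beltrami} has a homeomorphic solution. It can be chosen so that it and its inverse satisfy local H\"older estimates depending only on $\kappa$.
\end{enumerate}
\end{prop}

The size of the chart in (i) depends on the regularity of $J$, whereas (ii) uses ellipticity alone. This paper asks how much of (ii) survives in several variables, where the system is overdetermined.

\subsection{The main results}

\begin{defn}\label{Def:Tame}
Let $K\ge1$. A smooth almost complex structure $J$ on $U$ is \textbf{$K$-tame} if there is a smooth closed real $2$-form $\omega$ on $U$ such that, for all tangent vectors $v,v'$,
\[|Jv|\le K|v|,\qquad|\omega(v,v')|\le K|v||v'|,\qquad\omega(v,Jv)\ge K^{-1}|v|^2 .\]
A measurable structure is a \textbf{$K$-tame limit} on $U$ if it is the almost everywhere limit of a sequence of smooth \emph{integrable} $K$-tame structures on $U$. The taming forms may vary along the sequence.
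\end{defn}

Every smooth system \eqref{Eq:Beltrami} is tamed by the standard symplectic form, with $K$ depending only on $\kappa$. The complex structure of a K\"ahler metric $g$ with $K^{-1}|v|^2\le g(v,v)\le K|v|^2$ is $K$-tame. The Nijenhuis tensor of a merely measurable $J$ is not defined, so we express integrability through approximation. When $n=1$, every measurable coefficient in \eqref{Eq:Beltrami} gives a tame limit by mollification.

\begin{defn}\label{Def:Chart}
A \textbf{holomorphic chart} for $J$ on an open set $V$ is a homeomorphism $F$ from $V$ onto an open subset of $\C^n$ with the following properties. Both $F$ and $F^{-1}$ are locally H\"older continuous, and the $J$-holomorphic functions on any open subset of $V$ are exactly the functions $g\circ F$ with $g$ holomorphic.
\end{defn}

\begin{thm}\label{Thm:AE}
Let $n\ge1$ and $K\ge1$, and let $J$ be a $K$-tame limit on $U\subseteq\C^n$. Then there is a relatively closed set $S\subset U$ of measure zero such that $J$ has a holomorphic chart near every point of $U\setminus S$. Thus $U\setminus S$, with its sheaf of $J$-holomorphic functions, is a complex manifold.

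More precisely, there is an $\eps_0=\eps_0(n,K)>0$ such that $J$ has a holomorphic chart near the center of every ball $B\subseteq U$ on which $|B|^{-2}\int_B\int_B|J(x)-J(y)|\,dx\,dy\le\eps_0$. In particular one can take $S=\varnothing$ if $J$ is continuous or has vanishing mean oscillation.
\end{thm}

The theorem follows from an estimate for smooth structures. We write $B_r$ for the ball of radius $r$ centered at the origin and $z$ for the identity map.

\begin{thm}[The key estimate]\label{Thm:Key}
Let $n\ge1$ and $K\ge1$. There are $\alpha_0\in(0,1)$ and $C>0$, depending only on $n$ and $K$, such that for every $\eta\in(0,\frac1{10}]$ there is an $\eps=\eps(n,K,\eta)>0$ with the following property.

If $J$ is a smooth integrable $K$-tame structure on $B_{10}$ and $\int_{B_{10}}|J-\Js|<\eps$, then there is a $J$-holomorphic coordinate system $F:B_3\to\C^n$ such that $\sup_{B_3}|F-z|+\|\nabla(F-z)\|_{L^2(B_3)}\le\eta$ and
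\begin{equation}\label{Eq:BiHolder}
C^{-1}|x-y|^{1/\alpha_0}\le|F(x)-F(y)|\le C|x-y|^{\alpha_0},\qquad x,y\in B_3 .
\end{equation}
\end{thm}

Here $K$ is arbitrary. The structure may be far from $\Js$ on a set of small measure, and it may oscillate there at every scale. The chart covers that set as well. The same is true in the following version of the Ahlfors--Bers theorem, which has no exceptional set.

\begin{cor}\label{Cor:Global}
Let $J$ be a $K$-tame limit on every ball of $\C^n$, and suppose that $R^{-2n}\int_{B_R}|J-\Js|\to0$ as $R\to\infty$. Then $J$ has a holomorphic chart that maps $\C^n$ onto $\C^n$.
\end{cor}

For \eqref{Eq:Beltrami} the condition at infinity holds if $A\in L^p(\C^n)$ for some $p<\infty$. We also obtain a measurable form of the case of Nirenberg's complex Frobenius theorem \cite{Nirenberg} that concerns families of complex structures.

\begin{cor}\label{Cor:Family}
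Let $(J_s)_{s\in\R^q}$ be $K$-tame limits on $U$ that depend continuously on $s$ in $L^1_\loc(U)$. Let $x_0$ be a Lebesgue point of $J_{s_0}$. Then there is a continuous map $F(x,s)$ near $(x_0,s_0)$ such that each $F(\cdot,s)$ is a holomorphic chart for $J_s$.
\end{cor}

Boundedness of $J$ cannot replace taming.

\begin{thm}\label{Thm:Sharp}
Let $n\ge3$. There is a real-analytic almost complex structure on $\C^n$ that has no holomorphic chart on any open set, and that is an almost everywhere limit of smooth integrable structures which are orthogonal for the Euclidean metric.
\end{thm}

We do not decide whether the set $S$ in Theorem \ref{Thm:AE} can always be taken empty, as it can when $n=1$.

\subsection{Historical remarks}

Nijenhuis and Woolf \cite{NW} and Malgrange \cite{Malgrange} proved the Newlander--Nirenberg theorem for structures of class $C^{1+\eps}$. Webster \cite{Webster} gave a proof by rapid iteration. Hill and Taylor \cite{HT1} reached $C^r\cap H^{s,p}$ with $r+s>1$ and $sp>2n$, which includes $C^r$ for $r>\frac12$. Finite regularity in Nirenberg's theorem was studied by Hill and Taylor \cite{HT2} and Gong \cite{Gong}. The optimal H\"older--Zygmund exponents were found by Street \cite{Street} for elliptic structures and by Yao \cite{Yao} in general. Yao's paper is the starting point of this one.

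In these works the structure is at least H\"older continuous, so a dilation turns it into a small perturbation of a constant structure. The tame class is invariant under dilations, and this reduction is not available. We know of no published result for $n\ge2$ that controls the size of a chart without a modulus of continuity. A structure with $C^1$ holomorphic coordinates is locally a tame limit, as one sees by mollifying the coordinates. However, our hypothesis differs in kind from the distributional one in \cite{HT1}, and we do not reprove that theorem. Elliptic complexes with bounded measurable coefficients were used for a different purpose by Donaldson and Sullivan \cite{DS}.

Tamed complex structures are also called Hermitian-symplectic \cite{ST}, and the $(1,1)$-part of a taming form is a pluriclosed metric. The identity in Lemma \ref{Lem:Identity} is a special case of Cavalcanti's identity of Laplacians for such metrics \cite{Cavalcanti}, which extends work of Gualtieri \cite{Gualtieri}. We include a proof in order to show that no derivatives of $J$ enter the constants. The integrable structures in Theorem \ref{Thm:Sharp} go back to Blanchard \cite{Blanchard}; see also \cite{BSV}.

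\subsection{Idea of the proof}

We start from a map $F$ close to the identity and make $\db F$ smaller by a rapidly convergent iteration. Unlike in \cite{Webster}, we never change coordinates. Indeed the approximations need not be injective, and we control only their H\"older and Morrey norms.

The first step is a regularity statement for forms. In the tame class there is no estimate for the derivatives of the coefficients of a $(0,q)$-form. We show that, modulo a $\db$-exact term, such a form is nevertheless the $(0,q)$-part of an ordinary $q$-form of class $H^1$ (Proposition \ref{Prop:Regular}). This resembles the regular decompositions used for Maxwell's equations \cite{BS}. It allows us to multiply forms by $\nabla F$.

The second step replaces the homotopy formula on a ball, since no pseudoconvex domain of definite size is known in advance. We use the Koszul complex of $F-w$, with $w\in\C^n$ as a parameter; compare \cite{Hormander}. This complex is contractible away from $\{F=w\}$, so it needs no boundary condition. For the standard structure its cohomology is $\C$. We turn this fact into an approximate homotopy property for $J$, and show that the property improves quadratically along the iteration (Proposition \ref{Prop:Transfer}). Setting $w=F(x)$ in the homotopy solves $\db u=\db F$ up to a smaller error (Proposition \ref{Prop:Solve}).

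The limit is a proper holomorphic map of degree one. Taming makes it injective and makes its inverse H\"older continuous.

\subsection{Notation and organization}

Constants $C,c>0$ depend only on $n$ and $K$. Norms are Euclidean unless otherwise stated. We write $\Lambda$ for the bundle of complex forms of all degrees, and $\Lambda^{p,q}$ for the forms of $J$-type $(p,q)$. The projection $\pi:\Lambda\to\Lambda^{0,*}$ is multiplicative and bounded by $C$. The operator $\db$ always refers to $J$, and $\db_0$ refers to $\Js$. For integrable $J$ we have $\db\pi=\pi d$.

In Sections \ref{Sec:Dolbeault}--\ref{Sec:Key}, $J$ is a smooth integrable $K$-tame structure on $B_{10}$ with taming form $\omega$. Its smoothness is used only qualitatively. Section \ref{Sec:Dolbeault} contains the linear estimates and Section \ref{Sec:Koszul} treats the Koszul complex. We prove Theorem \ref{Thm:Key} in Section \ref{Sec:Key}, Theorem \ref{Thm:AE} and the corollaries in Section \ref{Sec:Measurable}, and Theorem \ref{Thm:Sharp} in Section \ref{Sec:Sharp}.

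\section{The Dolbeault Complex of a Tame Structure}\label{Sec:Dolbeault}

\subsection{An identity for Dirac operators}

Put $E=e^{i\omega/2}\in\Lambda$ and $G_q=E\wedge\bigoplus_{q'\le q}\Lambda^{*,q'}$.

\begin{lem}\label{Lem:Identity}
There are a smooth Hermitian metric on $\Lambda$, equivalent to the Euclidean one with constant $C$, and an orthogonal splitting $\Lambda=W^0\oplus\dots\oplus W^n$ into smooth subbundles, such that $G_q=W^0\oplus\dots\oplus W^q$ and
\begin{equation}\label{Eq:Dirac}
d+d^*=2(\delta+\delta^*).
\end{equation}
Here $\delta$ is the component of $d$ that maps sections of $W^q$ to sections of $W^{q+1}$. Adjoints are taken for this metric and Lebesgue measure.
\end{lem}

\begin{proof}
Let $\phi\mapsto\phi^t$ reverse the order of the factors in a wedge product. Orient Lebesgue measure $dV$ by $J$, and define a Hermitian form on $\Lambda$ by
\[Q(\phi,\psi)\,dV=i^n[\phi^t\wedge\bar\psi]_{2n}.\]
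The $Q$-adjoints of $\xi\wedge$ and $X\lrcorner$ are $\bar\xi\wedge$ and $\bar X\lrcorner$, for complex covectors $\xi$ and vectors $X$. By Stokes' theorem,
\begin{equation}\label{Eq:Skew}
\textstyle\int Q(d\phi,\psi)\,dV=-\int Q(\phi,d\psi)\,dV\qquad\text{for compactly supported }\phi .
\end{equation}

At a given point write $\omega=i\sum_j\zeta^j\wedge\bar\zeta^j+\sigma+\bar\sigma$, where $(\zeta^j)$ is a basis of $\Lambda^{1,0}$ and $\sigma\in\Lambda^{2,0}$. This is possible because $\omega$ tames $J$. Let $W^0=G_0$. For $\phi\in\Lambda^{*,0}$ write $\tilde\phi=e^{i\sigma}\wedge\phi=\sum_I\tilde\phi_I\zeta^I$. Since $E^t=\bar E=e^{-i\omega/2}$, we have
\[Q(E\wedge\phi,E\wedge\phi)\,dV=i^n\Big[\tilde\phi^t\wedge\prod_j(1+\zeta^j\wedge\bar\zeta^j)\wedge\overline{\tilde\phi}\Big]_{2n}=\sum_I|\tilde\phi_I|^2\prod_j(i\zeta^j\wedge\bar\zeta^j).\]
Thus $Q$ is positive definite on $W^0$.

Let $(Z_j)$ be the $(1,0)$-vectors dual to $(\zeta^j)$, and put $V_j=E\circ(\bar Z_j\lrcorner)\circ E^{-1}=\bar Z_j\lrcorner-\frac i2(\bar Z_j\lrcorner\,\omega)\wedge$. The $V_j$ anticommute and annihilate $W^0$. The $Q$-adjoint of $V_j$ is $\bar V_j$, and
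\[V_j\bar V_k+\bar V_kV_j=i\omega(Z_k,\bar Z_j)=-\delta_{jk}.\]
Let $W^q$ be the span of the spaces $\bar V_{j_1}\cdots\bar V_{j_q}W^0$ with $j_1<\dots<j_q$. By these relations, such spaces are mutually $Q$-orthogonal and $(-1)^qQ$ is positive definite on $W^q$. Counting dimensions gives $\Lambda=\bigoplus W^q$. Both $G_q$ and $W^0\oplus\dots\oplus W^q$ are the common kernel of the products of $q+1$ of the $V_j$, so they agree. In particular $W^q$ is the $Q$-orthogonal complement of $G_{q-1}$ in $G_q$, and it is a smooth subbundle.

Let $P$ act by $(-1)^q$ on $W^q$, and take the metric $Q(P\phi,\psi)$. It depends continuously on the value of $(J,\omega)$ at the point. That value ranges over a compact set determined by $K$, which gives the uniform equivalence.

Since $dE=0$ and $J$ is integrable, $d$ maps sections of $G_q$ to sections of $G_{q+1}$. By \eqref{Eq:Skew}, $d$ also lowers $q$ by at most one. So $d=\delta+\delta_0+\delta_{-}$, where the three terms change $q$ by $1$, $0$ and $-1$. Again by \eqref{Eq:Skew}, $d^*=-PdP=\delta-\delta_0+\delta_-$. Comparing degrees gives $\delta^*=\delta_-$, and \eqref{Eq:Dirac} follows.
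\end{proof}

\subsection{Representatives of class $H^1$}

\begin{prop}\label{Prop:Regular}
Let $\gamma\in L^2(B_{10};\Lambda^{0,q})$ satisfy $\db\gamma\in L^2$. Then there are a $q$-form $\beta$ and a $(q-1)$-form $\beta'$, depending linearly on $\gamma$, such that
\[\gamma=\pi\beta+\db\pi\beta'\quad\text{on }B_8,\qquad\|\beta\|_{H^1(B_8)}+\|\beta'\|_{H^1(B_8)}\le C(\|\gamma\|_{L^2}+\|\db\gamma\|_{L^2}).\]
\end{prop}

\begin{proof}
For $\phi\in W^q$, let $T\phi$ be the $\Lambda^{*,q}$-component of $E^{-1}\wedge\phi$. Then $T:W^q\to\Lambda^{*,q}$ is an isomorphism, $|T|+|T^{-1}|\le C$, and $T\delta=\db T$. In particular $\delta^2=0$.

Normalize $\|\gamma\|_{L^2}+\|\db\gamma\|_{L^2}=1$ and put $\hat\gamma=T^{-1}\gamma$. Using the metric of Lemma \ref{Lem:Identity}, let $\psi$ minimize $\|\hat\gamma-\delta\psi\|^2+\|\psi\|^2$ among the $L^2$ sections of $W^{q-1}$ with $\delta\psi\in L^2$. Put $\phi=\hat\gamma-\delta\psi$. Both depend linearly on $\gamma$, and in the sense of distributions
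\[\delta^*\phi=\psi,\qquad\delta^*\psi=0,\qquad\delta\phi=T^{-1}\db\gamma,\qquad\delta\psi=\hat\gamma-\phi .\]
So $\phi$, $\psi$ and their images under $\delta+\delta^*$ have $L^2$ norm at most $C$. The operator \eqref{Eq:Dirac} is elliptic with smooth coefficients, hence $\phi,\psi\in H^1_\loc$.

Take $\chi\in C_c^\infty(B_9)$ equal to $1$ on $B_8$. The commutator $[\delta+\delta^*,\chi]$ is bounded by $C$. Since $d^2=0$, \eqref{Eq:Dirac} gives
\[\|d(\chi\phi)\|\le\|(d+d^*)(\chi\phi)\|=2\|(\delta+\delta^*)(\chi\phi)\|\le C,\]
and likewise for $\psi$. Let $\phi_1$ be the degree $q$ part of $E^{-1}\wedge\chi\phi$, and let $\psi_1$ be the degree $q-1$ part of $E^{-1}\wedge\chi\psi$. As $dE=0$, the forms $\phi_1,\psi_1,d\phi_1,d\psi_1$ have $L^2$ norm at most $C$. The $(0,q)$-component of the equation $\gamma=T\phi+\db T\psi$ reads $\gamma=\pi\phi_1+\db\pi\psi_1$ on $B_8$.

Let $R$ be the Euclidean codifferential composed with the Newtonian potential. Then $dR+Rd=I$ on compactly supported forms, and $R:L^2(B_9)\to H^1(B_9)$ is bounded. Since $\db\pi=\pi d$, the forms $\beta=Rd\phi_1$ and $\beta'=R\phi_1+Rd\psi_1$ are as required.
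\end{proof}

\subsection{Scalar estimates}

Put $d^cf=-df\circ J=2i\db f-i\,df$ and $\Lc f=d(d^cf\wedge\omega^{n-1})$. If $v$ is real and $dv=X\lrcorner\,\omega$, then
\[n\,dv\wedge d^cv\wedge\omega^{n-1}=\omega(X,JX)\,\omega^n\ge c|\nabla v|^2dV .\]
Thus $\Lc$ is a real, uniformly elliptic operator in divergence form with bounded coefficients. Since $\omega$ is closed,
\begin{equation}\label{Eq:Weak}
\textstyle\int dv\wedge d^cf\wedge\omega^{n-1}=2i\int dv\wedge\db f\wedge\omega^{n-1},\qquad f\in H^1(V),\ v\in H^1_0(V).
\end{equation}

\begin{lem}\label{Lem:Scalar}
There is an $\alpha=\alpha(n,K)\in(0,\frac12)$ such that the following hold for every open $V\subseteq B_{10}$.
\begin{enumerate}
\item For $f\in H^1(V)$ there is a $v\in H^1_0(V)$ with $\Lc(f-v)=0$ and $\|v\|_{H^1}\le C\|\db f\|_{L^2(V)}$.
\item If $\Lc u=0$ on $V$, $B(x,2R)\subseteq V$ and $0<t\le R\le1$, then
\[\|u\|_{C^{2\alpha}(B(x,R))}+t^{1-n-2\alpha}\|\nabla u\|_{L^2(B(x,t))}\le CR^{-C}\|u\|_{L^2(V)}.\]
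\end{enumerate}
\end{lem}

\begin{proof}
Part (i) follows from \eqref{Eq:Weak} and the Lax--Milgram lemma. Part (ii) is the De Giorgi--Nash--Moser estimate \cite[Theorem 8.24]{GT}, followed by Caccioppoli's inequality for $u-u(x)$.
\end{proof}

We fix this $\alpha$ and put $\nu=\alpha/(4n)$. For functions on $\C^n$ we use the norm
\[\|f\|_\Mc=\sup|f|+\sup_{x\in\C^n,\ 0<t\le1}t^{1-n-\alpha}\|\nabla f\|_{L^2(B(x,t))}.\]
By Morrey's lemma $\|f\|_{C^\alpha}\le C\|f\|_\Mc$. We also need the following form of the standard trace inequality for Morrey weights.

\begin{lem}\label{Lem:Mult}
Suppose that $\|g\|_{L^2(B(x,t))}\le Ct^{n-1+\alpha}$ for all $x\in\C^n$ and $t\le1$. Then for $\phi\in H^1(\C^n)$,
\[\|g\phi\|_{L^2}\le C\big(\|g\|_{L^2}\|\phi\|_{L^2}\big)^\nu\|\phi\|_{H^1}^{1-\nu}.\]
\end{lem}

\begin{proof}
Write $\phi=\sum_{k\ge0}\phi_k$ as a sum of dyadic martingale differences, so that $\phi_k$ is constant on the dyadic cubes $\Delta$ of side $2^{-k}$. By Poincar\'e's inequality $\|\phi_k\|_{L^2}\le C\min(2^{-k}\|\phi\|_{H^1},\|\phi\|_{L^2})$. Therefore
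\[\|g\phi_k\|_{L^2}\le2^{nk}\sup_\Delta\|g\|_{L^2(\Delta)}\|\phi_k\|_{L^2}\le C\min\big(2^{-\alpha k}\|\phi\|_{H^1},\,2^{nk}\|g\|_{L^2}\|\phi\|_{L^2}\big).\]
Take the geometric mean with weights $1-\nu$ and $\nu$. The resulting series converges because $n\nu<\alpha(1-\nu)$.
\end{proof}

\section{Koszul Complexes with Parameters}\label{Sec:Koszul}

\subsection{Families of forms near a graph}

A smooth map $F:\C^n\to\C^n$ is \textbf{admissible} if $\|F-z\|_\Mc\le\frac1{10}$. Such a map is surjective by Brouwer's theorem. Put $m=n+2$, and let $4\le r\le5$ and $0<h\le\frac1{10m}$. For $0<t\le1$ we define
\begin{gather*}
X_r=\{x:|F(x)|<r\},\qquad\Nc_t=\{(x,w):|w|<r+th,\ |F^l(x)-w^l|<th\text{ for }1\le l\le n\},\\
\Ec=\|\db F\|_{L^2(X_{r+mh})},\qquad\rho=\Ec^\nu .
\end{gather*}
The projection of $\Nc_1$ to the $x$-space lies in $X_{r+(m-1)h}$, and $X_{r+mh}\subset B_6$.

In this section $A\lesssim B$ means $A\le Ch^{-C}B$. Here $C$ may also depend on the values of $t$ involved, of which we use only finitely many. Since $F$ is H\"older continuous, changing a radius in these definitions by a fixed fraction of $h$ moves the boundary by at least $ch^{1/\alpha}$. By mollifying characteristic functions we obtain smooth cutoffs between such sets whose derivatives of bounded order are $\lesssim1$. All cutoffs below are of this kind. It matters that they are not taken to be functions of $F$.

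Let $e_1,\dots,e_n$ be symbols of degree $-1$ that anticommute with one another and with $1$-forms. A \textbf{family} is an expression $c=\sum_Ic_I(x,w)e_I$ in which each $c_I(\cdot,w)$ is a section of $\Lambda^{0,*}$. We write $c^0=c_\varnothing$ for its $e$-free part and $c^\flat(x)=c(x,F(x))$ for its restriction to the graph. We use the odd derivations
\[\iota=\sum_l(F^l(x)-w^l)\frac\partial{\partial e_l},\qquad D=\db+\iota,\qquad\text{so that}\qquad D^2=\sum_l\db F^l\wedge\frac\partial{\partial e_l}.\]
Here $\db$ acts in $x$ only. Thus $D$ has degree $1$ and commutes with $\partial/\partial\bar w^l$. For an integer $0\le s\le n+4$ put
\[\|c\|_{s,t}=\sum_{j\le s}\|\nabla_w^jc\|_{L^2(\Nc_t)},\qquad\tn c_{s,t}=\inf\big\{\|\beta\|_{s,t}+\|\nabla_x\beta\|_{s,t}:\pi\beta=c\text{ on }\Nc_t\big\},\]
where the coefficients of the \textbf{lift} $\beta$ are arbitrary forms in $x$. We omit the index $s$ when it is fixed. Since $D\pi\beta=\pi(d_x+\iota)\beta$, we have $\|c\|_t+\|Dc\|_t\le C\tn c_t$.

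\begin{lem}\label{Lem:Calculus}
Let $F$ be admissible and let $0<t'<t\le1$.
\begin{enumerate}
\item We have $\tn{\iota c}_{t'}\lesssim\tn c_t$ and $\|D^2c\|_{t'}\lesssim\rho\tn c_t$.
\item If $\tn c_t<\infty$, then there is a family $\tilde c=\pi\beta$ that equals $c$ on $\Nc_{t'}$, such that $\beta$ has compact support in $\Nc_t$ and
\[\|\beta\|_t+\|\nabla_x\beta\|_t\lesssim\tn c_t,\qquad\|D\tilde c\|_t\lesssim\|Dc\|_t+\rho\tn c_t .\]
\item If $\|b\|_t+\|Db\|_t<\infty$, then $b=c+Da$ on $\Nc_{t'}$ with $\tn c_{t'}+\tn a_{t'}\lesssim\|b\|_t+\|Db\|_t$.
\item If $s\ge n+1$, then $\|b^\flat\|_{L^2(X_r)}\lesssim\|b\|_t$. If moreover $b$ is a scalar function, then
\[\|b^\flat\,\db F\|_{L^2(X_r)}\lesssim\rho\tn b_t,\qquad\|b^\flat\,\nabla F\|_{L^2(X_r)}\lesssim\|b\|_t^\nu\tn b_t^{1-\nu}.\]
\end{enumerate}
\end{lem}

\begin{proof}
Lemma \ref{Lem:Mult} applies to the restrictions of $|\nabla F|$ and $|\db F|$ to $X_{r+mh}$. Applying it for each $w$ to a cutoff times $\nabla_w^j\beta$, where $\beta$ is a lift of $c$, gives (i).

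For (ii), put $t''=(t+t')/2$. Let $\chi_l(x,w)$ equal $1$ where $|F^l-w^l|\le t'h$ and $0$ where $|F^l-w^l|\ge t''h$. Let $\chi_0(w)$ equal $1$ on $B_{r+t'h}$ and $0$ outside $B_{r+t''h}$. Put
\[p_l=\chi_l+\frac{\db\chi_l\,e_l}{F^l-w^l},\qquad p=\chi_0\,p_1\cdots p_n .\qquad\text{Then}\quad Dp_l=-\frac{\db F^l\wedge\db\chi_l\,e_l}{(F^l-w^l)^2}.\]
So $p=1$ on $\Nc_{t'}$, $p$ is supported in $\overline{\Nc_{t''}}$, and $|\nabla_w^jDp|\lesssim|\db F|$. Replacing $\db\chi_l$ by $d_x\chi_l$ gives a lift $\hat p$ with $|\nabla_w^j\hat p|\lesssim1$ and $|\nabla_w^j\nabla_x\hat p|\lesssim1+|\nabla F|$. Take $\tilde c=pc$, and let $\beta$ be $\hat p$ times a lift of $c$. The estimates follow from Lemma \ref{Lem:Mult} as in (i).

For (iii), take a cutoff $\chi$ that is supported in $\Nc_t$ and equals $1$ on $\Nc_{t'}$. Since $\db b=Db-\iota b$, we have $\|\db(\chi b)\|_t\lesssim\|b\|_t+\|Db\|_t$. Apply Proposition \ref{Prop:Regular} to the coefficients of $(\chi b)(\cdot,w)$. Its operators are linear and independent of $w$, so they commute with $\nabla_w$. We obtain $\chi b=\pi\beta+\db\pi\beta'$ with the corresponding bounds. Take $a=\pi\beta'$ and $c=\pi\beta-\iota a$, and use (i).

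For (iv), put $\phi(x)=\|(\chi b)(x,\cdot)\|_{H^{n+1}(\C^n)}$ with the same $\chi$. By Sobolev's inequality $|b^\flat|\le C\phi$ on $X_r$. Also $\|\phi\|_{L^2}\lesssim\|b\|_t$, and $\|\phi\|_{H^1}\lesssim\tn b_t$ when $b$ is scalar. Now apply Lemma \ref{Lem:Mult} to $\phi$.
\end{proof}

The next definition says that, up to a relative error $\theta$, the cohomology of $D$ is spanned by the constant $1$.

\begin{defn}\label{Def:H}
Let $M\ge1$ and $\theta\ge0$. An admissible map $F$ has \textbf{property $\Hp(r,h;M,\theta)$} if the following holds for $s=n+3$ and $s=n+4$. Every family $c$ with $\tn c_{s,1}<\infty$ can be written on $\Nc_{1/2}$ as
\[c=\lambda+Da+b,\]
where $\lambda$ is a scalar function of $w$ alone, and
\[\|\lambda\|_{H^s(B_{r+h/2})}+\tn a_{s,1/2}\le M\tn c_{s,1},\qquad\|b\|_{s,1/2}\le M\|Dc\|_{s,1}+\theta\tn c_{s,1}.\]
\end{defn}

If $c$ has degree $k$, then by passing to homogeneous components we may assume that $a$ has degree $k-1$, that $b$ has degree $k$, and that $\lambda=0$ unless $k=0$.

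\subsection{The initial homotopy}

\begin{prop}\label{Prop:Initial}
There is an $M_0=M_0(n,K)$ such that for every $\theta>0$ the identity map has property $\Hp(5,\frac1{10m};M_0,\theta)$, provided that $\int_{B_{10}}|J-\Js|$ is small enough in terms of $n$, $K$ and $\theta$.
\end{prop}

\begin{proof}
Let $\pi_0$ and $D_0=\db_0+\iota$ be the operators associated with $\Js$ and $F=z$. We use the well-known harmonic oscillator of the Koszul complex; see \cite{Bismut}. Declare the monomials in $d\bar z^l$ and $e_l$ to be orthonormal. On $L^2(\C^n)$, for fixed $w$,
\[\Box_w:=D_0D_0^*+D_0^*D_0=-\tfrac14\Delta+|z-w|^2+\textstyle\sum_l(N_l+N_l^*),\]
where $N_l$ is multiplication by $d\bar z^le_l$. The scalar part has discrete spectrum and simple lowest eigenvalue $n$. The matrix part is a tensor sum of $n$ matrices with eigenvalues $-1,0,0,1$. Hence $\ker\Box_w$ is spanned by
\[\Upsilon=e^{-|z-w|^2}\textstyle\prod_l(1-d\bar z^le_l)=\exp(-D_0\Sigma),\qquad\Sigma=\sum_l(\bar z^l-\bar w^l)e_l .\]
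Note that $\Upsilon=1+D_0\Xi$ with the smooth family $\Xi=-\Sigma\int_0^1\exp(-tD_0\Sigma)\,dt$.

Let $\Pi_w$ be the orthogonal projection onto $\Upsilon$ and put $H_w=D_0^*(\Box_w+\Pi_w)^{-1}$. Then $I=\Pi_w+D_0H_w+H_wD_0$. In the Sobolev scale of the harmonic oscillator, $\Box_w+\Pi_w$ is an isomorphism of order two that depends smoothly on $w$. Therefore $H_w$ and its $w$-derivatives map $H^k_{\mathrm{comp}}$ to $H^{k+1}_\loc$ for every integer $k$, locally uniformly in $w$.

Let $\tn c_1=1$. Take $\tilde c=\pi\beta$ from Lemma \ref{Lem:Calculus}(ii), with $t=1$ and $t'=\frac12$. Put $\xi=(d_x+\iota)\beta$, so that $D\tilde c=\pi\xi$ and $D_0\pi_0\beta=\pi_0\xi$. Define $\lambda(w)$ by $\Pi_w\pi_0\beta=\lambda\Upsilon$, and put $\hat a=H_w\pi_0\beta+\lambda\Xi$. Then
\[\pi_0\beta=\lambda+D_0\hat a+H_w\pi_0\xi .\]
We have $\|\lambda\|_{H^s}\le C$, and the $w$-derivatives of $\hat a$ up to order $s$ are bounded by $C$ in $L^2_wH^2_x(B_8)$. With $a=\pi\hat a$, the remainder $b=\tilde c-\lambda-Da$ equals
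\begin{equation}\label{Eq:InitialError}
b=H_w\pi_0D\tilde c+(\pi-\pi_0)\big(\beta-(d_x+\iota)\hat a\big)-H_w\pi_0(\pi-\pi_0)\xi .
\end{equation}
Let $o(1)$ denote a quantity that tends to zero with $\int|J-\Js|$. Since $|\pi-\pi_0|\le C|J-\Js|$ is bounded, Lemma \ref{Lem:Mult} shows that multiplication by $\pi-\pi_0$ has norm $o(1)$ from $H^1$ to $L^2$. By duality it has norm $o(1)$ from $L^2$ to $H^{-1}$. So the last two terms of \eqref{Eq:InitialError} are $o(1)$. Also $\db z=(\pi-\pi_0)dz$, so $\rho=o(1)$, and the first term is at most $C\|Dc\|_1+o(1)$.
\end{proof}

\subsection{Improving the homotopy}

In the next proposition, primes denote the objects associated with $F'$, $r'$ and $h'$. It is important that $M'$ depends only linearly on $M$.

\begin{prop}\label{Prop:Transfer}
Let $F$ have property $\Hp(r,h;M,\theta)$. Let $F'$ be admissible with $\eta:=\sup|F'-F|\le h/4$, and let $4\le r'\le r$ and $h'=h/4$. Suppose that
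\[\theta_*:=\theta+M(\eta+\rho')\le1 .\]
Then $F'$ has property $\Hp(r',h';M',\theta')$ with $M'\lesssim M$ and $\theta'\lesssim\theta_*^2+M^2\rho'$.
\end{prop}

\begin{proof}
We have $\Nc'_1\subseteq\Nc_{1/2}$. The operator $D-D'$ is of order zero, independent of $w$, and bounded by $C\eta$.

We first show that, for $t\in\{1,\frac34\}$, a family $c$ on $\Nc'_t$ can be written on $\Nc'_{t-1/4}$ as $c=\lambda+D'a_1+c_1$, with
\begin{equation}\label{Eq:OneStep}
\|\lambda\|_{H^s}+\tn{a_1}\lesssim M\tn c,\qquad\tn{c_1}\lesssim M\|D'c\|+\theta_*\tn c,\qquad\|D'c_1\|\lesssim\|D'c\|+M\rho'\tn c .
\end{equation}
The norms on the left are taken on $\Nc'_{t-1/4}$, except for that of $\lambda$, which is taken on $B_{r+h/2}$. Those on the right are taken on $\Nc'_t$. We use Lemma \ref{Lem:Calculus} for $F'$ four times, decreasing $t$ by $\frac1{16}$ each time.

Let $\tilde c$ be given by Lemma \ref{Lem:Calculus}(ii), extended by zero to $\Nc_1$. Then $\tn{\tilde c}\lesssim\tn c$ and $\|D\tilde c\|\lesssim\|D'c\|+(\rho'+\eta)\tn c$. The hypothesis on $F$ gives $\tilde c=\lambda+Da+b$ on $\Nc'_1$. Thus, where $\tilde c=c$, we have
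\[c=\lambda+D'a+b_1,\qquad b_1=b+(D-D')a,\qquad\|b_1\|\lesssim M\|D'c\|+\theta_*\tn c ,\]
and $\|\lambda\|_{H^s}+\tn a\lesssim M\tn c$. Since $D'b_1=D'c-D'^2a$, Lemma \ref{Lem:Calculus}(i) gives $\|D'b_1\|\lesssim\|D'c\|+M\rho'\tn c$. By Lemma \ref{Lem:Calculus}(iii),
\[b_1=c_1+D'a_0,\qquad\tn{c_1}+\tn{a_0}\lesssim M\|D'c\|+\theta_*\tn c .\]
Put $a_1=a+a_0$. The first two estimates in \eqref{Eq:OneStep} follow, since $\|D'c\|\le C\tn c$. The third follows from $D'c_1=D'c-D'^2a_1$ and Lemma \ref{Lem:Calculus}(i).

Now let $c$ be a family on $\Nc'_1$. If $M\|D'c\|\ge\tn c$, then $\lambda=0$, $a=0$, $b=c$ is a decomposition of the required kind. Otherwise \eqref{Eq:OneStep} gives $\tn{c_1}\lesssim\tn c$. Apply \eqref{Eq:OneStep} once more, to $c_1$. On $\Nc'_{1/2}$ we obtain $c=\lambda+\lambda_2+D'(a_1+a_2)+c_2$, where $\|\lambda_2\|_{H^s}+\tn{a_2}\lesssim M\tn{c_1}\lesssim M\tn c$ and
\[\tn{c_2}\lesssim M\|D'c_1\|+\theta_*\tn{c_1}\lesssim M\|D'c\|+(M^2\rho'+\theta_*^2)\tn c .\qedhere\]
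\end{proof}

\subsection{Approximate solution of the $\db$-equation}

\begin{prop}\label{Prop:Solve}
Let $F$ have property $\Hp(r,h;M,\theta)$, and suppose that $\tau:=\theta+\rho\le1$. Let $\gamma\in L^2(X_{r+mh};\Lambda^{0,1})$ satisfy $\db\gamma=0$. Then there is a function $u$ on $X_{r-h}$ with
\[\|u\|_{H^1(X_{r-h})}\lesssim M^2\|\gamma\|_{L^2},\qquad\|\db u-\gamma\|_{L^2(X_{r-h})}\lesssim M^2\tau^\nu\|\gamma\|_{L^2}.\]
\end{prop}

\begin{proof}
Normalize $\|\gamma\|_{L^2}=1$. Applying Proposition \ref{Prop:Regular} to a cutoff times $\gamma$, we write $\gamma=c+\db u_0$ on $X_{r+(m-1)h}$, where $c=\pi\beta$ and $\|\beta\|_{H^1}+\|u_0\|_{H^1}\lesssim1$. Regard $c$ as a family of degree $1$ that is independent of $w$. Then $Dc=0$. Property $\Hp$ with $s=n+4$ gives, on $\Nc_{1/2}$,
\begin{equation}\label{Eq:First}
c=Da+b,\qquad\tn a\lesssim M,\qquad\|b\|\lesssim\theta .
\end{equation}
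Here $a$ has degree $0$, so $a^0$ is a scalar function.

Write $\partial_l=\partial/\partial w^l$ and $\partial_{\bar l}=\partial/\partial\bar w^l$. Differentiating \eqref{Eq:First} gives $D\partial_{\bar l}a=-\partial_{\bar l}b$. Extend $\partial_{\bar l}a$ by Lemma \ref{Lem:Calculus}(ii), and apply property $\Hp$ with $s=n+3$. On $\Nc_{1/4}$ we get
\[\partial_{\bar l}a=\lambda_l+Da_l+b_l,\qquad\|\lambda_l\|_{C^2(B_r)}+\tn{a_l}\lesssim M^2,\qquad\|b_l\|\lesssim M^2\tau .\]
Since $a_l$ has degree $-1$, the $e$-free part of this equation has the form
\begin{equation}\label{Eq:Second}
\partial_{\bar l}a^0=\lambda_l+\textstyle\sum_k(F^k-w^k)a_{lk}+b_l^0 .
\end{equation}
By Lemma \ref{Lem:Calculus}(i) this also gives $\tn{b_l^0}_{n+3,1/8}\lesssim M^2$.

We claim that the form $\lambda=\sum\lambda_l\,d\bar w^l$ is almost $\db_0$-closed. Put $\mu_{kl}=\partial_{\bar k}\lambda_l-\partial_{\bar l}\lambda_k$. The sum in \eqref{Eq:Second} vanishes on the graph $w=F(x)$, and so do its $\bar w$-derivatives. Hence
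\[\mu_{kl}\circ F=(\partial_{\bar l}b_k^0-\partial_{\bar k}b_l^0)^\flat,\qquad\|\mu_{kl}\circ F\|_{L^2(X_r)}\lesssim M^2\tau ,\]
by Lemma \ref{Lem:Calculus}(iv). The $C^\alpha$ norm of $\mu_{kl}\circ F$ is $\lesssim M^2$. Averaging over balls of radius $ch^{1/\alpha}\tau^{1/(2n)}$ shows that $|\mu_{kl}\circ F|\lesssim M^2\tau^\nu$ on $X_{r-h/2}$. As $F$ is surjective, $|\db_0\lambda|\lesssim M^2\tau^\nu$ on $B_{r-h/2}$.

The Leray--Koppelman formula on $B_{r-h/2}$ reads $\lambda=\db_0P_1\lambda+P_2\db_0\lambda$. The operators $P_1$ and $P_2$ are bounded from $C^k(B_{r-h/2})$ to $C^k(B_{r-h})$ with norm $\lesssim1$, for $k=0,1$; see \cite{HL,Webster}. Thus $\varphi=P_1\lambda$ satisfies
\[\|\varphi\|_{C^1(B_{r-h})}\lesssim M^2,\qquad\|\lambda-\db_0\varphi\|_{C^0(B_{r-h})}\lesssim M^2\tau^\nu .\]

Put $u=u_0+(a^0)^\flat-\varphi\circ F$. The chain rule and Lemma \ref{Lem:Calculus}(iv) give $\|u\|_{H^1}\lesssim M^2$. Restricting the $e$-free part of \eqref{Eq:First} to the graph gives $(\db a^0)^\flat=c-(b^0)^\flat$. Together with \eqref{Eq:Second} this yields
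\[\db u-\gamma=-(b^0)^\flat+\sum_l\big(\partial_la^0-\partial_l\varphi\big)^\flat\,\db F^l+\sum_l\big(b_l^0+\lambda_l-\partial_{\bar l}\varphi\big)^\flat\,\db\overline{F^l}.\]
By Lemma \ref{Lem:Calculus}(iv), the three terms have $L^2$ norms $\lesssim\theta$, $\lesssim M^2\rho$ and $\lesssim M^2\tau^\nu$ respectively.
\end{proof}

\section{Proof of the Key Estimate}\label{Sec:Key}

\subsection{The iteration}

Put $h_j=4^{-j}/(10m)$, $r_0=5$ and $r_{j+1}=r_j-2mh_j$. Then $r_j>\frac92$ for all $j$. For $j\ge1$ we construct admissible maps $F_j$ such that
\begin{equation}\label{Eq:Induction}
\Lc F_j=0\ \text{ on }\{|F_j|<r_j+mh_j\},\qquad F_j\text{ has property }\Hp(r_j,h_j;M_j,\theta_j).
\end{equation}
We write $\Ec_j,\rho_j$ for the errors of $F_j$, and put $\tau_j=\theta_j+\rho_j$.

\medskip\noindent\textit{The first step.} By Lemma \ref{Lem:Scalar}(i) there is a $v\in H^1_0(B_9;\C^n)$ with $\Lc(z-v)=0$ and $\|v\|_{H^1}\le C\eps^{1/2}$. Put $F_1=z-\chi v$, where $\chi\in C_c^\infty(B_8)$ equals $1$ on $B_7$. Lemma \ref{Lem:Scalar}(ii), applied to $z-v$, gives
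\[\|\chi v\|_{C^{2\alpha}}\le C,\qquad\|\nabla(\chi v)\|_{L^2(B(x,t))}\le C\min(t^{n-1+2\alpha},\eps^{1/2}).\]
Hence $\|F_1-z\|_\Mc$ and $\rho_1$ tend to zero with $\eps$. By Propositions \ref{Prop:Initial} and \ref{Prop:Transfer}, \eqref{Eq:Induction} holds for $j=1$, with $M_1\le C$ and with $\tau_1\to0$ as $\eps\to0$.

\medskip\noindent\textit{The inductive step.} We drop the index $j$ and write primes for $j+1$. Apply Proposition \ref{Prop:Solve} to the components of $\db F$. This gives a map $u$ on $X_{r-h}$ with
\[\|u\|_{H^1}\lesssim M^2\Ec,\qquad\|\db(F-u)\|_{L^2}\lesssim M^2\tau^\nu\Ec .\]
By Lemma \ref{Lem:Scalar}(i) there is a $v\in H^1_0(X_{r-h};\C^n)$ with $\Lc(F-u-v)=0$ and $\|v\|_{H^1}\lesssim M^2\tau^\nu\Ec$. Since $\Lc F=0$, we have $\Lc(u+v)=0$ on $X_{r-h}$. In particular $u+v$ is smooth there. Let $\chi$ be a cutoff that equals $1$ on $X_{r-2h}$ and is supported in $X_{r-3h/2}$, and put
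\[F'=F-\chi\,(u+v).\]
By Lemma \ref{Lem:Scalar}(ii),
\begin{equation}\label{Eq:Increment}
\|F'-F\|_\Mc\lesssim M^2\Ec\le M^2\tau .
\end{equation}

Assume for the moment that $F'$ is admissible and that $\sup|F'-F|\le h/4$. Then $\{|F'|<r'+mh'\}\subseteq X_{r-2h}$, where $F'=F-u-v$. So $\Lc F'=0$ on this set, and
\[\Ec'\lesssim M^2\tau^\nu\Ec,\qquad\rho'\lesssim M^2\tau^{1+\nu^2}.\]
The number $\theta_*$ of Proposition \ref{Prop:Transfer} is therefore $\lesssim M^3\tau$. If it is at most $1$, that proposition gives \eqref{Eq:Induction} for $F'$, with $M'\lesssim M$ and $\tau'\lesssim M^6\tau^{1+\nu^2}$.

\medskip\noindent\textit{Convergence.} Since $h_j$ decreases geometrically, these bounds give
\[M_j\le C^{j^2},\qquad\tau_{j+1}\le C^{j^2}\tau_j^{1+\nu^2}.\]
If $\tau_1$ is small enough, it follows by induction that $\tau_j\le\tau_1^{(1+\nu^2/2)^{j-1}}$. For any fixed $C$, the sum $\sum_jC^{j^2}\tau_1^{(1+\nu^2/2)^{j-1}}$ tends to zero with $\tau_1$. Thus for small $\eps$ the provisional assumptions hold at every step.

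By \eqref{Eq:Increment} the maps $F_j-z$ converge in $\|\cdot\|_\Mc$. Let $F$ be the limit of the $F_j$. Then $\|F-z\|_\Mc\to0$ as $\eps\to0$. This gives the bounds for $F-z$ in Theorem \ref{Thm:Key} and the upper bound in \eqref{Eq:BiHolder}. Since $\Ec_j\to0$, we have $\db F=0$ on $X:=\{|F|<4\}\supset B_3$. So $F$ is a holomorphic map on the complex manifold $(X,J)$.

\subsection{Injectivity and the inverse map}

The map $F:X\to B_4$ is proper, so its fibers are compact analytic sets. They are finite. Indeed, $\omega^p$ is positive on every $J$-complex $p$-plane, so it has positive integral over any compact analytic set of dimension $p\ge1$. This is impossible because $\omega$ is exact on $B_{10}$.

The map $F:\C^n\to\C^n$ is properly homotopic to the identity, so it has degree $1$. At the points of a fiber over $B_4$, the local degrees of the finite holomorphic map $F$ are nonzero and have the same sign. Hence each such fiber is a single point, and $F:X\to B_4$ is biholomorphic.

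For the lower bound in \eqref{Eq:BiHolder} we use the argument of Gromov's Schwarz lemma \cite{Gromov}. Let $u$ be the restriction of $F^{-1}$ to a complex line. Let $\Delta_t$ be the disc of radius $t\le\frac12$ in this line about a point of $B_{7/2}$. Put $\mathcal A(t)=\int_{\Delta_t}|\nabla u|^2$, and let $L(t)$ be the length of $u(\partial\Delta_t)$. Then $L^2\le2\pi t\mathcal A'$. By taming, $\mathcal A(t)\le C\int_{\Delta_t}u^*\omega$. The radial primitive of $\omega$ about a point $x_0\in u(\partial\Delta_t)$ is bounded by $K|x-x_0|$. So Stokes' theorem gives $\mathcal A\le C\min(L,L^2)$, and therefore
\[\mathcal A^2\le Ct\mathcal A'\qquad\text{and}\qquad\mathcal A\le Ct\mathcal A'.\]
Integrating the first inequality from $\frac14$ to $\frac12$ gives $\mathcal A(\frac14)\le C$. The second then gives $\mathcal A(t)\le Ct^{c}$ for $t\le\frac14$. By Morrey's lemma, $F^{-1}$ is H\"older continuous on the intersection of $B_{13/4}$ with each complex line, with uniform exponent and constant. Any two points lie on such a line, and $F(B_3)\subset B_{13/4}$. This completes the proof of Theorem \ref{Thm:Key}.\qed

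\section{The Measurable Newlander--Nirenberg Theorem: Proofs}\label{Sec:Measurable}

\subsection{Limits of charts}

Let $J_i$ and $F_i$ be as in Theorem \ref{Thm:Key}, and suppose that $J_i\to J$ in $L^1(B_{10})$. By \eqref{Eq:BiHolder} a subsequence of the $F_i$ converges uniformly on $B_3$. We call any map obtained in this way a \textbf{limit chart} for $J$.

\begin{prop}\label{Prop:Limit}
Every limit chart $F$ is a holomorphic chart for $J$ on $B_3$.
\end{prop}

\begin{proof}
We pass to subsequences freely, so that $J_i\to J$ almost everywhere. The map $F$ satisfies \eqref{Eq:BiHolder}, hence it is a bi-H\"older homeomorphism onto an open set. Since $dF_i\to dF$ weakly in $L^2$, the map $F$ is $J$-holomorphic. So is $g\circ F$ for every holomorphic $g$.

Conversely, let $f$ be $J$-holomorphic on an open set $V\subseteq B_3$. A weak-$*$ limit of the taming forms is a bounded closed form that tames $J$ with the same constant. The identity \eqref{Eq:Weak} remains valid for this form. Hence $f$ solves a uniformly elliptic equation in divergence form, and $g:=f\circ F^{-1}$ is locally H\"older continuous. We must show that $g$ is holomorphic.

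The forms $\Omega_i=dF_i^1\wedge\dots\wedge dF_i^n$ have type $(n,0)$ for $J_i$, so $|\Omega_i|^2\le C|\det\nabla F_i|$. As the $F_i$ are injective and uniformly bounded, the $\Omega_i$ are bounded in $L^2$. Their weak limit $\Omega$ is closed and has type $(n,0)$ for $J$. Hence $u\Omega$ is closed for every $J$-holomorphic $u$.

Fix $w\in F(V)$. Choose smooth functions $\chi_l$ on $V$ that equal $1$ where $|F^l-w^l|\le t$ and $0$ where $|F^l-w^l|\ge t'$. Here $0<t<t'$ are so small that the closed polydisc of radius $t'$ about $w$ lies in $F(V)$. For $J$-holomorphic $u$ on $V$ put
\[\ell_w(u)=\int_Vu\,\Omega\wedge\frac{d\chi_1}{F^1-w^1}\wedge\dots\wedge\frac{d\chi_n}{F^n-w^n}.\]
This number does not depend on the cutoffs. Indeed, replace $\chi_1$ by another choice $\tilde\chi_1$. The form $(\chi_1-\tilde\chi_1)\,d\chi_2\wedge\dots\wedge d\chi_n$ has compact support in the set where $F^l\ne w^l$ for all $l$, and $u\Omega/\prod_l(F^l-w^l)$ is closed on that set. So the integral is unchanged, and the same holds for the other $\chi_l$. One choice of cutoffs works for all nearby $w$, so $\ell_w(u)$ is holomorphic in $w$.

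The analogous integral for $F_i$ and $u=1$ equals $\pm(2\pi i)^n$. To see this, take $\chi_l$ to be a function of $F_i^l$ and use Cauchy's formula. Passing to the limit with fixed cutoffs gives $\ell_w(1)=\pm(2\pi i)^n$.

Now take $t'=2t$ and $|\nabla\chi_l|\le Ct^{-1/\alpha_0}$. Then $|\ell_w(u)|\le Ct^{-C}\sup|u|$, where the supremum is over the set $\{\max_l|F^l-w^l|\le2t\}$. Apply this to $u=(g(w)-f)^N$ and let $t\to0$. Since $g$ is H\"older continuous, for a sufficiently large fixed $N$ we obtain
\[0=\ell_w\big((g(w)-f)^N\big)=\sum_{k=0}^N\binom Nk(-1)^k\ell_w(f^k)\,g(w)^{N-k}.\]
So $g$ is a continuous root of a monic polynomial with holomorphic coefficients. Locally we may remove the repeated factors of this polynomial. Then $g$ is holomorphic off the zero set of the discriminant, and hence everywhere by Riemann's extension theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{Thm:AE}]
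Suppose that the mean oscillation of $J$ on a ball $B$ is at most $\eps_0$. Then $J$ takes a value $J_1$ with $|J_1|\le K$ and $|B|^{-1}\int_B|J-J_1|\le\eps_0$. The inner product $|v|^2+|J_1v|^2$ is $J_1$-invariant. So there is a linear map $L$ with $LJ_1L^{-1}=\Js$ and $|L|,|L^{-1}|\le2K$. Apply $L$, a translation and a dilation. We obtain a $K'$-tame limit on $B_{10}$, with $K'$ depending only on $K$, such that $\int_{B_{10}}|J-\Js|\le C\eps_0$.

If $\eps_0$ is small, Theorem \ref{Thm:Key} applies to all but finitely many of the approximating structures. Proposition \ref{Prop:Limit} then gives a holomorphic chart near the center of $B$. The set of points that have a chart is open, and we have shown that it contains every Lebesgue point of $J$. Let $S$ be its complement. The transition maps are holomorphic by Definition \ref{Def:Chart}.
\end{proof}

\subsection{Global charts and charts with parameters}

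\begin{proof}[Proof of Corollary \ref{Cor:Global}]
By dilation, for large $k$ there are holomorphic charts $F_k$ on $B_{3\cdot2^k}$ with $F_k(0)=0$ and $|F_k-z|=o(2^k)$. The maps $g_k=F_k\circ F_{k+1}^{-1}$ are holomorphic on $B_{2^{k+1}}$ and differ from the identity by $o(2^k)$. By Cauchy's estimates $L_k:=g_k'(0)\to I$, and $|g_k(w)-L_kw|\le o(2^{-k})|w|^2$ on $B_{2^{k+1}}$.

Let $l$ be large and $k\ge l$. On $B_{2^l}$ these estimates give $|F_{k+1}|\le1.1|F_k|$, so $|F_k|\le1.1^{k-l}2^{l+1}$. Therefore
\[|L_l\cdots L_{k-1}F_k-L_l\cdots L_kF_{k+1}|\le1.1^{k-l}\,o(2^{-k})\,|F_{k+1}|^2\le(1.1^3/2)^{k-l}\,o(2^l).\]
Hence $G_l=\lim_kL_l\cdots L_{k-1}F_k$ exists on $B_{2^l}$. It satisfies $G_l=L_lG_{l+1}$ and $|G_l-F_l|=o(2^l)$. The map $G_l\circ F_l^{-1}$ is holomorphic and differs from the identity by $o(2^l)$. It follows that $G_l$ is a holomorphic chart on $B_{2^{l-1}}$ whose image contains $B_{2^{l-2}}$.

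Fix a large $l_0$. The maps $L_{l_0}\cdots L_{l-1}G_l$ fit together to form a holomorphic chart on $\C^n$. Its image contains the ball of radius $0.9^{l-l_0}2^{l-2}$ for every $l\ge l_0$, so it is all of $\C^n$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{Cor:Family}]
Fix a small $\eta>0$. After an affine change of variables we may assume that $x_0=0$, and that for $s$ near $s_0$ the structure $J_s$ has a limit chart $F_s$ on $B_3$ with $|F_s-z|\le\eta$. Let $\mathcal O_s$ be the closure in $C(\overline{B_2};\C^n)$ of the maps $P\circ F_s$, where $P$ is a holomorphic polynomial map.

We claim that $s\mapsto\mathcal O_s$ is lower semicontinuous. Let $s_i\to s$. A subsequence of the $F_{s_i}$ converges uniformly to a map $\tilde F$, which is a limit chart for $J_s$ by a diagonal argument. By Proposition \ref{Prop:Limit}, $P\circ F_s=g\circ\tilde F$ with $g$ holomorphic on $B_{5/2}$. Approximating $g$ by its Taylor polynomials shows that the distance from $P\circ F_s$ to $\mathcal O_{s_i}$ tends to zero along the subsequence. This proves the claim.

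Consequently the closures of the nonempty convex sets $\{G\in\mathcal O_s:\sup|G-z|<2\eta\}$ form a lower semicontinuous family. Michael's theorem \cite{Michael} states that a lower semicontinuous family of nonempty closed convex subsets of a Banach space, over a metric space, has a continuous selection. Let $F(\cdot,s)$ be such a selection. Then $F(\cdot,s)\circ F_s^{-1}$ is holomorphic on $B_{7/4}$ and within $3\eta$ of the identity. For small $\eta$ it is injective on $B_{3/2}$, so $F(\cdot,s)$ is a holomorphic chart on $B_1$.
\end{proof}

\section{The Sharpness of the Taming Hypothesis}\label{Sec:Sharp}

\begin{proof}[Proof of Theorem \ref{Thm:Sharp}]
For a smooth function $\varphi=\varphi(z^1)$ consider the vector fields
\[\partial_{\bar z^1},\qquad\partial_{\bar z^2}-\varphi\,\partial_{z^3},\qquad\partial_{\bar z^3}+\varphi\,\partial_{z^2},\qquad\partial_{\bar z^4},\ \dots,\ \partial_{\bar z^n}.\]
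They span a rank $n$ subbundle that is isotropic for the complexified Euclidean metric. So they are the $(0,1)$-vectors of an orthogonal almost complex structure $J_\varphi$, whose value depends real-analytically on the value of $\varphi$. If $\varphi$ is holomorphic, the fields commute and $J_\varphi$ is integrable.

There are holomorphic polynomials $\varphi_k$ that converge to $\bar z^1$ almost everywhere. To see this, take finitely many disjoint closed squares of diameter less than $1/k$ that cover the disc $\{|z^1|<k\}$ up to a set of measure $2^{-k}$. On their union $\bar z^1$ is within $1/k$ of a locally constant function. By Runge's theorem that function is within $1/k$ of a polynomial $\varphi_k$. Convergence almost everywhere follows from the Borel--Cantelli lemma.

Thus $J:=J_{\bar z^1}$ is the almost everywhere limit of the $J_{\varphi_k}$. A $J$-holomorphic function is annihilated, as a distribution, by the fields above and by their commutators $-\partial_{z^3}$ and $\partial_{z^2}$. It is therefore locally independent of $z^2$ and $z^3$. So no $J$-holomorphic map is injective on an open set.
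\end{proof}

\begin{remark}
The structure in this example is not integrable. In contrast, every smooth tame limit is integrable. Indeed, the charts in Theorem \ref{Thm:AE} are then smooth by elliptic regularity. By Sard's theorem their differentials are invertible on a dense set, and the Nijenhuis tensor vanishes there.
\end{remark}

\end{document}
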